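\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Hsf}{\mathsf{H}}
\newcommand{\Ksf}{\mathsf{K}}
\newcommand{\Lsf}{\mathsf{L}}
\newcommand{\Psf}{\mathsf{P}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\Leb}{Leb}
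\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\St}{St}

\begin{document}

\title{A rigidity theorem for Anosov groups of minimal critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\alpha_k$-critical exponent of a relatively $\Psf_k$-Anosov subgroup of $\PSL(d,\Cb)$ is at least the topological dimension $n$ of its limit set. We prove that equality forces the group to be, modulo a finite subgroup, a lattice in $\Isom(\Hb^{n+1})$. For strongly irreducible groups and $n\ge2$, equality holds exactly when the group is a lattice in its Zariski closure and the identity component of this closure is the product of $\SO_0(n+1,1)$ with a compact group. Canary, Zhang and Zimmer proved this rigidity for hyperconvex groups and $n=2$. We do not assume hyperconvexity, any regularity of the limit set, or the absence of cusps.
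\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the smallest value that a simple root critical exponent of an Anosov group can take. For $\Gamma\subset\PSL(d,\Cb)$, the \emph{$\alpha_k$-critical exponent} $\delta^{\alpha_k}(\Gamma)$ is the abscissa of convergence of
\[
\sum_{\gamma\in\Gamma}\left(\frac{\sigma_{k+1}(\gamma)}{\sigma_k(\gamma)}\right)^s,
\]
where $\sigma_1\ge\dots\ge\sigma_d$ denote singular values. Building on work of Pozzetti--Sambarino--Wienhard \cite{PSW1} and Farre--Pozzetti--Viaggi \cite{FPV}, Canary--Zhang--Zimmer \cite{CZZ} showed that a $(d-k)$-hyperconvex group has $\delta^{\alpha_k}(\Gamma)=2$ precisely when its boundary is a two-sphere. Their rigidity theorem says that such a group, if strongly irreducible, comes from a uniform lattice in $\PSL(2,\Cb)$ through an irreducible representation. The proof uses hyperconvexity to see that the limit set is a holomorphic curve.

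We show that the coincidence of the critical exponent with the topological dimension is by itself enough for rigidity. We work with relatively Anosov groups, the higher rank analogues of geometrically finite Kleinian groups. These include all Anosov groups. We write $\Lambda_k(\Gamma)$ for the limit set in the Grassmannian of $k$-planes and $\dim$ for topological dimension. Zariski closures are always real. The first theorem has no irreducibility hypothesis.

\begin{theorem}\label{thm:general}
Suppose that $\Gamma\subset\PSL(d,\Cb)$ is relatively $\Psf_k$-Anosov and $n=\dim\Lambda_k(\Gamma)\ge1$. Then $\delta^{\alpha_k}(\Gamma)\ge n$. If equality holds, then:
\begin{enumerate}
\item There are a homomorphism $\pi:\Gamma\to\Isom(\Hb^{n+1})$, with finite kernel and with image a lattice, and a $\pi$-equivariant homeomorphism $\Lambda_k(\Gamma)\to\Sb^n$.
\item Let $V_1\subset\wedge^k\Cb^d$ be the span of $\Lambda_k(\Gamma)$ and let $V_0\subset V_1$ be its largest proper invariant subspace. If $n\ge2$, then the image of $\Gamma$ in $\PGL(V_1/V_0)$ is a lattice in its Zariski closure, whose identity component is isomorphic to $\SO_0(n+1,1)$.
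\end{enumerate}
\end{theorem}

For strongly irreducible groups we obtain a complete description of the equality case.

\begin{theorem}\label{thm:irreducible}
Suppose that $\Gamma\subset\PSL(d,\Cb)$ is strongly irreducible and relatively $\Psf_k$-Anosov, with Zariski closure $\Gsf$, and that $n=\dim\Lambda_k(\Gamma)\ge2$. Then $\delta^{\alpha_k}(\Gamma)=n$ if and only if $\Gamma$ is a lattice in $\Gsf$ and $\Gsf^0\cong\SO_0(n+1,1)\times\Ksf$ for some compact group $\Ksf$.
\end{theorem}

Hyperconvexity consists of three Anosov conditions and a transversality condition on triples of limit points. The rigidity theorem of \cite{CZZ} is therefore a special case of the next statement, in which the condition on triples is absent.

\begin{corollary}\label{cor:complex}
Suppose that $\Gamma\subset\PSL(d,\Cb)$ is strongly irreducible and relatively $\Psf_j$-Anosov for all $j\in\{k-1,k,k+1\}\cap\{1,\dots,d-1\}$, and that $\dim\Lambda_k(\Gamma)=2$. Then $\delta^{\alpha_k}(\Gamma)\ge2$, with equality if and only if $\Gamma$ is the image of a lattice under a holomorphic irreducible representation $\PSL(2,\Cb)\to\PSL(d,\Cb)$.
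\end{corollary}

For Zariski dense subgroups of an arbitrary simple Lie group we can include the case $n=1$.

\begin{theorem}\label{thm:simple}
Let $\Gsf$ be a connected simple real Lie group with trivial center, and let $\alpha$ be a simple restricted root. Suppose that $\Gamma\subset\Gsf$ is Zariski dense and relatively $\Psf_\alpha$-Anosov, and that $n=\dim\Lambda_\alpha(\Gamma)\ge1$. Then $\delta^\alpha(\Gamma)\ge n$, and:
\begin{enumerate}
\item If $n\ge2$, equality holds if and only if $\Gsf\cong\SO_0(n+1,1)$ and $\Gamma$ is a lattice.
\item If $n=1$, equality holds if and only if $\Lambda_\alpha(\Gamma)$ is a rectifiable Jordan curve. This can only happen when the root space $\mathfrak g_\alpha$ is one-dimensional.
\end{enumerate}
\end{theorem}

For Anosov groups $n=\mathrm{vcd}(\Gamma)-1$, by Bestvina--Mess \cite{BM}. So in higher rank a Zariski dense $\Psf_\alpha$-Anosov subgroup of a simple group satisfies $\delta^\alpha(\Gamma)>\mathrm{vcd}(\Gamma)-1$ as soon as $\mathrm{vcd}(\Gamma)\ge3$.

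Known examples show the limits of these statements.
\begin{itemize}
\item Every Hitchin group has $\delta^{\alpha_k}=1$ \cite{PS}, so there is no algebraic rigidity when $n=1$. We do not list the pairs $(\Gsf,\alpha)$ that occur in that case.
\item Hausdorff dimension cannot replace the critical exponent. There are Zariski dense Anosov subgroups of $\SL(n+2,\Rb)$ whose limit set is a $\mathcal C^1$ sphere of dimension $n$ \cite{Benoist}.
\item The block diagonal examples in \cite{CZZ} show that in the reducible case the remaining composition factors can be arbitrary.
\item The factor $\Ksf$ does occur: tensor the standard representation of an arithmetic lattice with a Galois conjugate of compact type, and take $k=n+2$.
\item Doubly degenerate Kleinian surface groups have $\delta=n=2$ and are not lattices, so geometric finiteness is needed.
\end{itemize}
We do not reprove the implication in \cite{CZZ} that a hyperconvex group of exponent $2$ has a two-sphere as its boundary.

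\subsection*{The context}
In rank one, theorems of this type go back to Bowen \cite{Bowen} and were developed by Yue \cite{Yue}, Bourdon \cite{Bourdon} and Bonk--Kleiner \cite{BK}. Kapovich \cite{Kapovich} treated geometrically finite Kleinian groups in all dimensions.

In higher rank, the inequality $\delta^{\alpha_k}\ge n$ for Anosov groups follows from the bounds on Hausdorff dimension in \cite{GMT,PSW1}. Our contribution is the equality case. The earlier rigidity results closest to ours start from some control on the shape of the limit set. Besides \cite{CZZ}, there is the theorem of Bowen type of Farre--Pozzetti--Viaggi \cite{FPV2} for hyperconvex surface groups. There are also the results of Pozzetti--Sambarino--Wienhard \cite{PSW2} and Kim--Zimmer \cite{KZ} on the Hilbert critical exponent of groups whose limit set is a $\mathcal C^1$ or Lipschitz manifold. For Anosov groups, the fact that a Lipschitz limit curve gives exponent $1$, which is one direction of Theorem~\ref{thm:simple}(2), is in \cite{PSW2}.

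\subsection*{Outline of proofs}
Our strategy is modelled on that of Bonk--Kleiner \cite{BK}. They blow up a Lipschitz map to $\Rb^n$, following David--Semmes \cite{DS}, and then apply a theorem of Tukia. Their result requires an Ahlfors regular metric for which the action is uniformly quasi-M\"obius and cocompact on triples. We have no such metric to start from, since the group may contract different directions at different rates.

Instead we let $\Gamma$ act on a compact space of affine maps from the limit set to $\Rb^n$, which we call projections. They play the role of the tangent projections of \cite{FPV}, but they need not be injective. If the exponent is $n$, a Patterson--Sullivan measure lets us blow up a projection to one which does not compress disjoint shadows (Section~\ref{sec:regular}). The fibers of such a projection have zero length. A further blow-up is a homeomorphism onto $\Rb^n$, and in this coordinate $\Gamma$ is uniformly quasiconformal (Section~\ref{sec:sphere}). Uniformly quasiconformal actions are also used in \cite{FPV} and in the alternative argument sketched in \cite{CZZ}.

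A last blow-up, as in the proof of Mostow rigidity, shows that the conjugacy to a M\"obius group is itself a projection. It is thus a rational map, and this determines the Zariski closure (Section~\ref{sec:rigidity}). Section~\ref{sec:curves} deals with $n=1$.

\section{Background}

\subsection{Relatively Anosov groups}
Let $\Gamma$ be a finitely generated, non-elementary, relatively hyperbolic group whose peripheral subgroups, if any, are finitely generated. Let $\Lambda$ be its Bowditch boundary, with a fixed metric $\dist$. For distinct elements $\gamma_j$ we write $\gamma_j\to(a,b)$ if $\gamma_j\to a$ locally uniformly on $\Lambda\setminus\{b\}$. In that case $\gamma_j^{-1}\to(b,a)$. Every sequence of distinct elements has a subsequence of this kind, and every point of $\Lambda$ occurs as $a$ and as $b$. The space $\Lambda$ is perfect and the action on it is minimal. All of this also holds for finite index subgroups.

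All but countably many points of $\Lambda$ are conical. In a cusp space, a ray towards a conical point returns infinitely often to a fixed neighborhood of an orbit \cite{BowditchRH}. Hence there is $\epsilon_0>0$ such that every conical point $y$ has a \emph{conical sequence}, by which we mean a sequence with
\begin{equation}\label{eq:conical}
\gamma_j\to(y,b),\qquad\gamma_j^{-1}y\to a,\qquad\dist(a,b)>2\epsilon_0.
\end{equation}
We also require that $\Lambda$ contain three points at mutual distances greater than $2\epsilon_0$. We are free to decrease $\epsilon_0$.

Following Zhu--Zimmer \cite{ZZ}, such a group $\Gamma\subset\PSL(d,\Cb)$ is \emph{relatively $\Psf_k$-Anosov} if there is a continuous equivariant map $y\mapsto(y^k,y^{d-k})$ from $\Lambda$ to pairs of subspaces of the indicated dimensions, with two properties. First, $y^k\oplus z^{d-k}=\Cb^d$ for $y\ne z$. Second, if $\gamma_j\to(a,b)$, then $\gamma_jx\to a^k$ locally uniformly on the $k$-planes $x$ transverse to $b^{d-k}$. The map $y\mapsto y^k$ identifies $\Lambda$ with $\Lambda_k(\Gamma)$. By \cite[Thm.~1.7]{ZZ}, there are $A,C>0$ with
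\begin{equation}\label{eq:ZZ}
\frac{\sigma_1(\gamma)}{\sigma_d(\gamma)}\le C\left(\frac{\sigma_k(\gamma)}{\sigma_{k+1}(\gamma)}\right)^A\quad\text{for all }\gamma\in\Gamma.
\end{equation}
From now on $\Gamma$ is relatively $\Psf_k$-Anosov and $n=\dim\Lambda\ge1$.

\subsection{Admissible representations}
Let $V$ be a Hermitian vector space of dimension $N\ge2$ and let $\rho:\Gamma\to\PGL(V)$ be a representation. Norms and singular values of $\rho(\gamma)$ are those of a lift to $\SL(V)$, and we often omit $\rho$. Put
\[
r(\gamma)=\frac{\sigma_2(\rho(\gamma))}{\sigma_1(\rho(\gamma))}=\frac{\norm{\wedge^2\rho(\gamma)}}{\norm{\rho(\gamma)}^2},
\]
and let $\delta(\rho)$ be the abscissa of convergence of $\sum r(\gamma)^s$. We call $\rho$ \emph{admissible} if there are continuous equivariant maps $y\mapsto\xi(y)=[v_y]\in\Pb(V)$ and $y\mapsto[\ell_y]\in\Pb(V^*)$, with $v_y$ and $\ell_y$ of norm one, such that:
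\begin{enumerate}
\item[(A1)] $\ell_z(v_y)\ne0$ for $y\ne z$;
\item[(A2)] if $\gamma_j\to(a,b)$, then $[\rho(\gamma_j)]\to[v_a\otimes\ell_b]$ in $\Pb(\End V)$;
\item[(A3)] $\sigma_1(\rho(\gamma))/\sigma_N(\rho(\gamma))\le Cr(\gamma)^{-A}$ for some $A,C>0$ and all $\gamma$.
\end{enumerate}
By (A2), $r(\gamma_j)\to0$ along every sequence of distinct elements. Applying (A2) to $\gamma_j$ and $\gamma_j^{-1}$ shows that $(v_a\otimes\ell_b)(v_b\otimes\ell_a)$ is a scalar, so $\ell_b(v_b)=0$ for all $b$. Thus $\xi$ is an embedding.

The singular value decomposition and \eqref{eq:ZZ} show that the action of $\Gamma$ on $\wedge^k\Cb^d$ is admissible, with $\xi(y)=\wedge^ky^k$ and $r=\sigma_{k+1}/\sigma_k$.

\begin{lemma}\label{lem:top}
Let $\rho$ be admissible, let $V_1$ be the span of the $v_y$, and let $V_0=V_1\cap\bigcap_z\ker\ell_z$. The representation $\bar\rho$ on $V_1/V_0$ is admissible and strongly irreducible, and $V_0$ is the largest proper invariant subspace of $V_1$. If $g$ lifts $\rho(\gamma)$ and $\bar g$ is the induced map, then $\norm{\bar g}\asymp\norm g$ and $\bar r(\gamma)\le Cr(\gamma)$, uniformly in $\gamma$. If $\rho$ is completely reducible, then $V_0=0$.
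\end{lemma}

\begin{proof}
The $v_y$ and $\ell_y$ descend to non-zero vectors and functionals. They satisfy (A1) and $\ell_y(v_y)=0$, so the quotient has dimension at least two. Each limit $v_a\otimes\ell_b$ induces a non-zero map on the quotient. This gives (A2) and $\norm{\bar g}\asymp\norm g$. Since $\norm{\wedge^2\bar g}\le\norm{\wedge^2g}$ and $\norm{\bar g^{-1}}\le\norm{g^{-1}}$, we get $\bar r\le Cr$ and (A3).

Suppose that $W\subset V_1$ is invariant under a finite index subgroup $\Gamma'$ and is not contained in $V_0$. Choose $b$ with $\ell_b(W)\ne0$ and a sequence in $\Gamma'$ with $\gamma_j\to(a,b)$. Then $v_a\in W$ by (A2), so $W=V_1$ by minimality. The remaining assertions follow.
\end{proof}

\subsection{Dimension and stable values}
By minimality and the sum theorem \cite[Ch.~III]{HW}, every compact subset of $\Lambda$ with non-empty interior has dimension $n$. In particular conical points are dense.

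Let $D$ be a compact metric space and let $F:D\to\Rb^n$ be continuous. A point $w$ is a \emph{stable value} of $F$ if every continuous map sufficiently close to $F$ takes the value $w$. The set $\St(F|_D)$ of stable values is open, lies in $F(D)$, and increases with $D$. A point $y$ is a \emph{stable point} if $F(y)$ is a stable value of the restriction of $F$ to every compact neighborhood of $y$. A map is \emph{light} if its fibers are totally disconnected.

\begin{theorem}[{\cite[Prop.~3.2 and Lem.~3.7]{BK}}]\label{thm:stable}
If $F:D\to\Rb^n$ is light, then the fiber over each stable value contains a stable point. If also $\dim D\ge n$, then $F$ has a stable value.
\end{theorem}

\subsection{Quasiconformal groups}
For a homeomorphism $h$ between domains of $\Rb^n$, with $n\ge2$, let
\[
H_h(x,t)=\frac{\max_{|x'-x|=t}|h(x')-h(x)|}{\min_{|x'-x|=t}|h(x')-h(x)|}.
\]
We use two results. The first extends a theorem of Heinonen--Koskela \cite{HK}. In both, maps may reverse orientation.

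\begin{theorem}[Kallunki--Koskela \cite{KK}]\label{thm:KK}
If $\liminf_{t\to0}H_h(x,t)\le H$ for all $x$ outside a countable set, then $h$ is quasiconformal, with dilatation bounded in terms of $H$ and $n$.
\end{theorem}

\begin{theorem}[Tukia {\cite[Thms.~F and G]{Tukia}}]\label{thm:Tukia}
A uniformly quasiconformal group of homeomorphisms of $\Sb^n$, $n\ge2$, whose conical limit points have positive measure is quasiconformally conjugate to a group of M\"obius transformations.
\end{theorem}

\section{Projections and shadows}\label{sec:projections}

In Sections~\ref{sec:projections}--\ref{sec:sphere}, $\rho:\Gamma\to\PGL(V)$ is irreducible and admissible. The aim of this section is to set up covering arguments and to prove the following inequality.

\begin{theorem}\label{thm:inequality}
The series $\sum r(\gamma)^n$ diverges. In particular $\delta(\rho)\ge n$.
\end{theorem}

\subsection{Projections}
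For $z\in\Lambda$, let $\mathbb A_z=\Pb(V)\setminus\Pb(\ker\ell_z)$. We identify this affine chart with $\{v:\ell_z(v)=1\}$ and take its shortest vector as origin. A \emph{projection based at $z$} is a non-constant real affine map $F:\mathbb A_z\to\Rb^m$. Except in Section~\ref{sec:curves} we take $m=n$. We write $F(y)$ for $F(\xi(y))$ when $y\in\Lambda\setminus\{z\}$.

We have $F([v])=\mathrm{Re}\,(B(v)/\ell_z(v))$ for a complex linear map $B:V\to\Cb^m$. Let $\norm F$ be the Hilbert--Schmidt norm of the linear part of $F$. It equals $\norm{\ell_z\wedge B}$. We call $F$ \emph{normalized} if $\norm F=1$ and $F$ vanishes at the origin. The normalized projections, with all base points, form a compact space. If $F_j\to F$ in this space and $F$ is based at $z$, then $F_j\to F$ locally uniformly on $\Lambda\setminus\{z\}$.

If $\gamma\in\Gamma$, then $F\circ\gamma$ is a projection based at $\gamma^{-1}z$. Let $F\cdot\gamma$ be the normalized projection with
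\[
F\circ\gamma=\norm{F\circ\gamma}\,(F\cdot\gamma)+\text{constant}.
\]
This defines a right action by homeomorphisms on the normalized projections, and $\norm{F\circ\gamma\eta}=\norm{F\circ\gamma}\,\norm{(F\cdot\gamma)\circ\eta}$. For normalized $F$ we have $\norm{F\circ\gamma}=\norm{(\ell_z\wedge B)\circ\wedge^2\gamma}/\norm{\ell_z\circ\gamma}^2$, so
\begin{equation}\label{eq:size}
\left(\frac{\sigma_N(\gamma)}{\sigma_1(\gamma)}\right)^2\le\norm{F\circ\gamma}\le\frac{\sigma_1(\gamma)\sigma_2(\gamma)}{\norm{\ell_z\circ\gamma}^2}.
\end{equation}
Suppose that $F_j$ is normalized and based at $z_j$. By (A1), (A2) and the upper bound,
\begin{equation}\label{eq:contract}
z_j\to z,\quad\gamma_j\to(a,b),\quad a\ne z\quad\Longrightarrow\quad\norm{F_j\circ\gamma_j}=O(r(\gamma_j)).
\end{equation}

\subsection{Shadows}
For $0<\epsilon\le2\epsilon_0$ put
\[
K_\epsilon(z)=\{y\in\Lambda:\dist(y,z)\ge\epsilon\},\qquad\Oc^z_\epsilon(\gamma)=\gamma K_\epsilon(\gamma^{-1}z).
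\]
We call the compact set $\Oc^z_\epsilon(\gamma)\subset\Lambda\setminus\{z\}$ a \emph{shadow}, and abbreviate $\Oc^z=\Oc^z_{\epsilon_0}$. Notice that $\Oc^z_\epsilon(\gamma\eta)=\gamma\,\Oc_\epsilon^{\gamma^{-1}z}(\eta)$. By (A1), normalized projections are uniformly bounded on the corresponding sets $K_\epsilon$. So for every $F$ based at $z$,
\begin{equation}\label{eq:diam}
\diam F(\Oc^z_\epsilon(\gamma))\le C_\epsilon\norm{F\circ\gamma}.
\end{equation}

Let $y\ne z$ be conical, with a conical sequence as in \eqref{eq:conical}. Then $\gamma_j^{-1}z\to b$. Hence the shadows $\Oc^z_\epsilon(\gamma_j)$ eventually contain $y$ and shrink to $y$. Moreover $\norm{F\circ\gamma_j}\to0$ by \eqref{eq:contract}.

\begin{lemma}\label{lem:small}
Let $\epsilon\le\epsilon_0$, let $Q\subset\Lambda\setminus\{z\}$ be compact, and let $F$ be a normalized projection based at $z$. There is $C$ such that whenever $\Oc^z_\epsilon(\gamma)\subset Q$,
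\[
\norm{F\circ\gamma}\le Cr(\gamma)\quad\text{and}\quad\diam\xi(\Oc^z_\epsilon(\gamma))\le Cr(\gamma).
\]
\end{lemma}

\begin{proof}
It suffices to find $C$ along a sequence $\gamma_j\to(a,b)$ of such elements. Each $K_\epsilon(\gamma_j^{-1}z)$ contains two of our three separated points. So along a subsequence these sets contain a fixed point $y\ne b$, and $a=\lim\gamma_jy\in Q$. Thus $a\ne z$, and the first bound follows from \eqref{eq:contract}.

Also $\gamma_j^{-1}z\to b$. By (A1) and (A2), $\norm{\gamma_jv_y}\asymp\sigma_1(\gamma_j)$ uniformly for $y\in K_\epsilon(\gamma_j^{-1}z)$. The sine of the angle between $\gamma_jv_y$ and $\gamma_jv_{y'}$ is at most $\sigma_1(\gamma_j)\sigma_2(\gamma_j)/(\norm{\gamma_jv_y}\norm{\gamma_jv_{y'}})$, which gives the second bound.
\end{proof}

\begin{lemma}\label{lem:neighbors}
There is a finite set $S\subset\Gamma$ with the following property. If $F$ is based at $z$, the shadows $\Oc^z(\gamma)$ and $\Oc^z(\eta)$ intersect, and $\frac12\le\norm{F\circ\eta}/\norm{F\circ\gamma}\le2$, then $\gamma^{-1}\eta\in S$.
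\end{lemma}

\begin{proof}
Suppose not. Replacing $F$ by $F\cdot\gamma$, we obtain normalized projections $F_j$ based at $z_j$, elements $g_j\to(a,b)$ and points $y_j$ with
\[
\dist(y_j,z_j)\ge\epsilon_0,\qquad\dist(g_j^{-1}y_j,g_j^{-1}z_j)\ge\epsilon_0,\qquad\tfrac12\le\norm{F_j\circ g_j}\le2.
\]
By \eqref{eq:contract}, $z_j\to a$. Since $\norm{(F_j\cdot g_j)\circ g_j^{-1}}=\norm{F_j\circ g_j}^{-1}$, the same reasoning gives $g_j^{-1}z_j\to b$. But $y_j$ stays away from $a$, so $g_j^{-1}y_j\to b$ as well. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:vitali}
For each $\epsilon\le\epsilon_0$ there is $c_\epsilon>0$ with the following property. Let $F$ be based at $z$, let $O\subset\Lambda\setminus\{z\}$ be open, and let $E\subset O$ be $\sigma$-compact. Then there are pairwise disjoint shadows $\Oc^z_\epsilon(\gamma_i)\subset O$ with
\[
\sum_i\norm{F\circ\gamma_i}^n\ge c_\epsilon\Leb(F(E)).
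\]
\end{lemma}

\begin{proof}
For each conical $y\in E$ choose $\gamma$ with $y\in\Oc^z_\epsilon(\gamma)\subset O$ and $\norm{F\circ\gamma}\le1$. By \eqref{eq:diam}, the image of this shadow lies in the closed ball of radius $C_\epsilon\norm{F\circ\gamma}$ about $F(y)$. These balls cover all but countably many points of $F(E)$. Choose a disjoint subfamily whose fivefold enlargements cover all the balls. The corresponding shadows have disjoint images, so they are disjoint.
\end{proof}

\begin{lemma}\label{lem:positive}
There are a normalized projection $F$, based at some point $z$, and a compact set $Q\subset\Lambda\setminus\{z\}$ with $\Leb(F(Q))>0$.
\end{lemma}

\begin{proof}
Take any $z$ and any compact $Q\subset\Lambda\setminus\{z\}$ with non-empty interior. Choose real coordinates on $\mathbb A_z$. If every projection of $\xi(Q)$ to $n$ of the coordinates were a null set, then almost every translate of $\xi(Q)$ would consist of points with at most $n-1$ rational coordinates. The set of such points has dimension at most $n-1$ \cite[Ch.~III]{HW}, whereas $\dim Q=n$.
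\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
Take $F$ and $Q$ from Lemma~\ref{lem:positive}, and a compact neighborhood $Q'\subset\Lambda\setminus\{z\}$ of $Q$. Each conical point of $Q$ lies in $\Oc^z(\gamma)\subset Q'$ for infinitely many $\gamma$. For such shadows $\Leb(F(\Oc^z(\gamma)))\le Cr(\gamma)^n$, by \eqref{eq:diam} and Lemma~\ref{lem:small}. If the series converged, the Borel--Cantelli lemma would make $F(Q)$ a null set.
\end{proof}

\section{Regular projections}\label{sec:regular}

Let $c>0$. A normalized projection $F$ based at $z$ is \emph{$c$-regular} if
\begin{equation}\label{eq:regular}
\Leb\Big(\bigcup_{i=1}^pF(\Oc^z(\eta_i))\Big)\ge c\sum_{i=1}^p\norm{F\circ\eta_i}^n
\end{equation}
whenever $\Oc^z(\eta_1),\dots,\Oc^z(\eta_p)$ are pairwise disjoint. This condition is $\Gamma$-invariant.

It also passes to limits. Suppose that $F_j\to F$, with base points $z_j\to z$. Then any neighborhood of $\Oc^z(\eta)$ eventually contains $\Oc^{z_j}(\eta)$, and any neighborhood of $F(\Oc^z(\eta))$ eventually contains $F_j(\Oc^{z_j}(\eta))$. So disjointness of finitely many shadows is an open condition, the left side of \eqref{eq:regular} is upper semicontinuous, and the right side is continuous.

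The next theorem involves an auxiliary representation $\tau$, which will be used to find the compact factor in Theorem~\ref{thm:irreducible}. When $\tau$ is trivial, the hypothesis says that $\delta(\rho)=n$.

\begin{theorem}\label{thm:regular}
Let $\tau:\Gamma\to\PGL(U)$ be irreducible, where $\dim U\ge1$, and put $q(\gamma)=\norm{\tau(\gamma)}r(\gamma)$. Suppose that $\sum q(\gamma)^s<\infty$ for all $s>n$. Then $\tau(\Gamma)$ is bounded and, after decreasing $\epsilon_0$, there is a $c$-regular projection for some $c>0$.
\end{theorem}

The hypothesis enters only through a lower bound for the measure of shadows. The function $q$ need not come from a cocycle on $\Lambda$, so we perform Patterson's construction on a larger space. Kim--Zimmer use a different compactification for a similar purpose, see \cite{KZ}.

\begin{lemma}\label{lem:measure}
Under the hypotheses of Theorem~\ref{thm:regular}, and after decreasing $\epsilon_0$, there are a finite Borel measure $\nu$ on $\Lambda$ and $c_0>0$ such that $\nu(\Oc^z(\gamma))\ge c_0q(\gamma)^n$ for all $z\in\Lambda$ and $\gamma\in\Gamma$.
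\end{lemma}

\begin{proof}
In characteristic zero, tensor products of completely reducible representations are completely reducible. So $U\otimes\wedge^2V$ is a sum of irreducible representations $W$ of the group of unimodular lifts of $(\tau,\rho)$. Put $q_W(\gamma)=\norm\gamma_W/\norm\gamma_V^2$. Then $q\asymp\max_Wq_W$, so it suffices to find a measure for each $q_W$ and to add these measures. The function $q_W$ tends to zero, and $\sum q_W(\gamma)^t$ has abscissa of convergence $s\in[0,n]$.

The group $\Gamma$ acts by left multiplication on $Y=\Pb(\End V)\times\Pb(\End W)$, and each $\eta\in\Gamma$ defines a point $[\eta]\in Y$. The function
\[
J(\gamma,([S],[T]))=\frac{\norm{\gamma T}}{\norm T}\left(\frac{\norm S}{\norm{\gamma S}}\right)^2
\]
is continuous on $Y$, and $q_W(\gamma\eta)=J(\gamma,[\eta])q_W(\eta)$. By Patterson's lemma \cite{Patterson}, there is a positive non-decreasing function $f$ with $f(u+1)/f(u)\to1$ as $u\to\infty$, such that the measure
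\[
\sum_{\eta\in\Gamma}f(-\log q_W(\eta))\,q_W(\eta)^t\,\delta_{[\eta]}
\]
is finite for $t>s$ and infinite for $t=s$. Let $\mu$ be a weak limit, as $t\searrow s$, of the associated probability measures. Finite subsets of $\Gamma$ contribute nothing in the limit. Therefore
\[
\mu(\gamma E)=\int_EJ(\gamma,\cdot)^s\,d\mu
\]
for all Borel sets $E$. Moreover, by (A2), each point $p$ in the support of $\mu$ has first coordinate $[v_a\otimes\ell_b]$ for some $a=a(p)$ and $b$. The map $p\mapsto a(p)$ is continuous and equivariant. Let $\nu=a_*\mu$.

\medskip
\noindent\textbf{Claim:} There is $\epsilon>0$ such that for all $z\in\Lambda$ and all $R\in\End W$ of norm one, the set
\[
E(z,R)=\{p=([S],[T])\in\operatorname{supp}\mu:\dist(a(p),z)>\epsilon,\ \norm{RT}>\epsilon\norm T\}
\]
has measure greater than $\epsilon$.

\medskip
\noindent\emph{Proof of Claim:} Otherwise compactness and Fatou's lemma give $z$ and $R\ne0$ for which the relatively open set $\{a(p)\ne z,\ RT\ne0\}$ is null, and hence empty. Fix $p=([S],[T])$ in the support, which is $\Gamma$-invariant. For $y\in\Gamma a(p)$, let $W_y$ be the sum of the images of the maps $\gamma T$ with $\gamma a(p)=y$. Then $\gamma W_y=W_{\gamma y}$, and the $W_y$ span $W$ by irreducibility. Those with $y\ne z$ lie in $\ker R$. So $z\in\Gamma a(p)$, and $W_z$ is not contained in the sum of the other $W_y$. By equivariance, no $W_y$ is contained in the sum of the others. This is impossible, since the orbit is infinite and $W$ is finite dimensional. \hfill$\blacktriangleleft$

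\medskip
Decrease $\epsilon_0$ so that $\epsilon_0\le\epsilon$, and put $E=E(\gamma^{-1}z,\gamma/\norm\gamma_W)$. On $E$ we have $J(\gamma,\cdot)\ge\epsilon q_W(\gamma)$. Thus $\nu(\Oc^z(\gamma))\ge\mu(\gamma E)\ge\epsilon^{1+s}q_W(\gamma)^s$. Since $q_W$ is bounded and $s\le n$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $F$, $z$ and $Q$ from Lemma~\ref{lem:positive}, and a compact neighborhood $Q'\subset\Lambda\setminus\{z\}$ of $Q$. By Lemmas~\ref{lem:small} and~\ref{lem:measure}, there is $c_1>0$ with
\begin{equation}\label{eq:lower}
\nu(\Oc^z(\gamma))\ge c_1\norm{\tau(\gamma)}^n\norm{F\circ\gamma}^n\ge c_1\norm{F\circ\gamma}^n\quad\text{whenever }\Oc^z(\gamma)\subset Q'.
\end{equation}

Let $\lambda$ be the image of Lebesgue measure under a Borel section $F(Q)\to Q$. Then $\lambda\ne0$, and $\lambda(D)\le\Leb(F(D))$ for compact $D\subset Q$. Lemma~\ref{lem:vitali} and \eqref{eq:lower} give $\Leb(F(D))\le C\nu(O)$ for every open $O$ with $D\subset O\subset Q'$. So $\lambda\le C\nu$. Choose $t>0$ and a compact set $E\subset Q$ with $\nu(E)>0$ on which $d\lambda/d\nu\ge t$. Then
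\begin{equation}\label{eq:E}
\Leb(F(D))\ge t\,\nu(D\cap E)\quad\text{for all compact }D\subset Q'.
\end{equation}

For each integer $j\ge1/\epsilon_0$, choose an open set $O_j$ with $E\subset O_j\subset Q'$ and $\nu(O_j\setminus E)\le c_{1/j}\Leb(F(E))/j$. Apply Lemma~\ref{lem:vitali} to $E\subset O_j$ with $\epsilon=1/j$. The resulting shadows are disjoint, so at least one of them, say $\Oc^z_{1/j}(\gamma_j)\subset Q'$, satisfies
\begin{equation}\label{eq:dense}
\nu\big(\Oc^z_{1/j}(\gamma_j)\setminus E\big)\le\tfrac1j\norm{F\circ\gamma_j}^n.
\end{equation}
Pass to a subsequence along which $F_j=F\cdot\gamma_j$ converges to some $F_\infty$. Its base point $z_\infty$ is the limit of $z_j=\gamma_j^{-1}z$. For each fixed $\eta\in\Gamma$, the uniform continuity of $\eta^{-1}$ implies that $\Oc^z(\gamma_j\eta)\subset\Oc^z_{1/j}(\gamma_j)$ for all large $j$.

Suppose that the shadows $\Oc^{z_\infty}(\eta_1),\dots,\Oc^{z_\infty}(\eta_p)$ are disjoint. For large $j$ the shadows $\Oc^z(\gamma_j\eta_i)=\gamma_j\Oc^{z_j}(\eta_i)$ are then disjoint as well. Apply \eqref{eq:E} to their union, use \eqref{eq:lower} and \eqref{eq:dense}, and divide by $\norm{F\circ\gamma_j}^n$. We obtain
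\begin{equation}\label{eq:blowup}
\Leb\Big(\bigcup_iF_j(\Oc^{z_j}(\eta_i))\Big)\ge t\Big(c_1\sum_i\norm{\tau(\gamma_j\eta_i)}^n\norm{F_j\circ\eta_i}^n-\frac1j\Big).
\end{equation}
Letting $j\to\infty$ shows that $F_\infty$ is $tc_1$-regular.

Now take $p=1$ and $\eta_1=\eta$. By \eqref{eq:diam}, the left side of \eqref{eq:blowup} is at most $C\norm{F_j\circ\eta}^n$, and $\norm{F_j\circ\eta}\to\norm{F_\infty\circ\eta}>0$. So there is $M$, independent of $\eta$, such that $\norm{\tau(\gamma_j\eta)}\le M$ for all sufficiently large $j$. This includes the case $\eta=\mathrm{id}$. As the lifts are unimodular,
\[
\norm{\tau(\eta)}\le\norm{\tau(\gamma_j)^{-1}}\norm{\tau(\gamma_j\eta)}\le M^{\dim U}.\qedhere
\]
\end{proof}

\section{Uniformization}\label{sec:sphere}

In this section we identify $\Lambda$ with the sphere $\Sb^n=\Rb^n\cup\{\infty\}$.

\begin{theorem}\label{thm:uniformization}
If $\delta(\rho)=n$, then there are a homomorphism $\pi:\Gamma\to\Isom(\Hb^{n+1})$, with finite kernel and with image a lattice, and a $\pi$-equivariant homeomorphism $\phi:\Lambda\to\Sb^n$. If $n\ge2$, we can arrange that $\phi$ agrees on $\Lambda\setminus\{b\}$ with a projection based at $b$, for some $b\in\Lambda$.
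\end{theorem}

Assume that $\delta(\rho)=n$. By Theorem~\ref{thm:regular} we may fix $c>0$ so that the set $\Rc$ of $c$-regular projections is non-empty. It is compact and $\Gamma$-invariant.

\begin{lemma}\label{lem:light}
If $F\in\Rc$ is based at $z$, then $F$ is light on each compact set $Q\subset\Lambda\setminus\{z\}$.
\end{lemma}

\begin{proof}
Let $Z=Q\cap F^{-1}(w)$, and let $Q'\subset\Lambda\setminus\{z\}$ be a compact neighborhood of $Q$. Let $\Gamma_j$ be the set of $\gamma$ such that $\Oc^z(\gamma)$ meets $Z$ and lies in $Q'$, and $2^{-j-1}<\norm{F\circ\gamma}\le2^{-j}$. By \eqref{eq:diam}, $F$ maps these shadows into a ball of radius $C2^{-j}$ about $w$. By \eqref{eq:regular}, the size of a disjoint family of them is bounded independently of $j$. Applying Lemma~\ref{lem:neighbors} to a maximal disjoint family shows that $\#\Gamma_j$ is bounded.

For $\gamma\in\Gamma_j$, Lemma~\ref{lem:small}, (A3) and the lower bound in \eqref{eq:size} give
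\[
\diam\xi(\Oc^z(\gamma))\le Cr(\gamma)\le C'\norm{F\circ\gamma}^{1/(2A)}\le C'2^{-j/(2A)}.
\]
For every $j_0$, the shadows of the elements of $\bigcup_{j\ge j_0}\Gamma_j$ cover the conical points of $Z$. Hence $\xi(Z)$ has zero one-dimensional Hausdorff measure, and so it is totally disconnected.
\end{proof}

The fibers of $F$ are not yet known to be finite. The next proof adapts that of \cite[Thm.~3.4]{BK} by counting only stable points.

\begin{lemma}\label{lem:local}
Each $F\in\Rc$ restricts to an open embedding of some non-empty open subset of $\Lambda$ into $\Rb^n$.
\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_p$ are distinct stable points in a fiber $F^{-1}(w)$. Choose compact neighborhoods $D_i$ of the $y_i$ which lie in disjoint open subsets $O_i$ of $\Lambda\setminus\{z\}$, where $z$ is the base point. Let $B\subset\bigcap_i\St(F|_{D_i})$ be an open ball about $w$. For each $i$, apply Lemma~\ref{lem:vitali} to $D_i\cap F^{-1}(B)\subset O_i\cap F^{-1}(B)$. Together the resulting shadows form a disjoint family, and \eqref{eq:regular} gives $\Leb(B)\ge c\,c_{\epsilon_0}\,p\Leb(B)$. So $p$ is bounded.

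Now choose $w$ so that $p$ is maximal. By Theorem~\ref{thm:stable} and Lemma~\ref{lem:light}, $p\ge1$. For the same reason, each $D_i$ contains a stable point over each $w'\in B$. By maximality it contains exactly one.

We claim that every $y\in F^{-1}(B)$ is one of these $p$ points over $w'=F(y)$. If not, choose disjoint compact neighborhoods $D'$ of $y$ and $D_1',\dots,D_p'$ of the $p$ points. Shrink $D'$ so that $F(D')\subset\bigcap_i\St(F|_{D_i'})$. Since $\dim D'=n$, the map $F|_{D'}$ has a stable value. The fiber over this value contains $p+1$ stable points, a contradiction.

Thus $F:D_1\cap F^{-1}(B)\to B$ is a proper continuous bijection, hence a homeomorphism. The set $\operatorname{int}(D_1)\cap F^{-1}(B)$ has the required property.
\end{proof}

Let $\Ec$ be the set of $F\in\Rc$ which define open embeddings $\Lambda\setminus\{z\}\to\Rb^n$, where $z$ is the base point of $F$. It is $\Gamma$-invariant.

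\begin{lemma}\label{lem:embed}
The set $\Ec$ is non-empty and compact. There is $t_0>0$ such that if $F\in\Ec$ is based at $z$ and $y\in K_{2\epsilon_0}(z)$, then
\begin{equation}\label{eq:ball}
B(F(y),2t_0)\subset F(K_{\epsilon_0}(z)).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $F_j\to F$ in $\Rc$, with $F$ based at $z$. Suppose also that each compact subset of $\Lambda\setminus\{z\}$ lies, for large $j$, in an open set on which $F_j$ is an open embedding. We show that $F\in\Ec$.

Let $y\ne z$. By Lemma~\ref{lem:light}, $y$ has arbitrarily small open neighborhoods $D$ with $F(y)\notin F(\partial D)$. Choose an open ball $B$ about $F(y)$ whose closure misses $F(\partial D)$. For large $j$, the set $F_j(D)\cap B$ contains $F_j(y)$ and is both open and closed in $B$. Therefore
\begin{equation}\label{eq:cover}
B\subset F_j(D)\quad\text{for all large }j.
\end{equation}
In the limit $B\subset F(\overline D)$, so $F$ is open. If $y'\notin\overline D$ and $F(y')=F(y)$, then $F_j(y')\in F_j(D)$ for large $j$, contrary to injectivity. So $F$ is injective, and $F\in\Ec$.

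This shows that $\Ec$ is closed. To see that it is non-empty, take $F\in\Rc$, an open set $O$ as in Lemma~\ref{lem:local}, and a conical point $y\in O$ with conical sequence $\gamma_j\to(y,b)$. A subsequence of $F\cdot\gamma_j$ converges to a projection based at $b$. The map $F\cdot\gamma_j$ is an open embedding on $\gamma_j^{-1}O$, and these sets eventually contain any compact subset of $\Lambda\setminus\{b\}$. So the limit lies in $\Ec$.

If there were no $t_0$, we could find $F_j\to F$ in $\Ec$ and $y_j\to y\in K_{2\epsilon_0}(z)$ for which \eqref{eq:ball} fails with radii tending to zero. This contradicts \eqref{eq:cover} for a small neighborhood $D$ of $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniformization}]
\emph{Step 1: $\Lambda$ is a sphere.} The base points of elements of $\Ec$ form a closed invariant set, so we may choose $F\in\Ec$ based at a conical point $z$. Let $\gamma_j\to(z,b)$ be a conical sequence, and fix $y\ne z$. For large $j$ we have $\gamma_j^{-1}y\in K_{2\epsilon_0}(\gamma_j^{-1}z)$. By \eqref{eq:ball} for $F\cdot\gamma_j$, the image of $F$ contains the ball of radius $2t_0\norm{F\circ\gamma_j}$ about $F(y)$.

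The base points of $F\cdot\gamma_j$ converge to a point other than $b$, and $\gamma_j^{-1}\to(b,z)$. So \eqref{eq:contract} gives
\[
\norm{F\circ\gamma_j}^{-1}=\norm{(F\cdot\gamma_j)\circ\gamma_j^{-1}}\to0.
\]
Hence $F:\Lambda\setminus\{z\}\to\Rb^n$ is onto, and it extends to a homeomorphism $F:\Lambda\to\Sb^n$.

\medskip
\emph{Step 2: for $n\ge2$, the action on $\Sb^n$ is uniformly quasiconformal.} Consider all tuples $(G,G',u,u')$ in which $G,G'\in\Ec$, the points $u,u'\in\Lambda$ are at distance at least $\epsilon_0/2$ from both base points, and $|G(u)-G(u')|=t_0$. They form a compact set, on which $|G'(u)-G'(u')|$ is continuous and positive. Let $H$ be the ratio of the maximum of this function to its minimum.

Let $g\in\Gamma$ and $F'=F\cdot g$. Up to a similarity, $FgF^{-1}$ is $h=F'\circ F^{-1}$. Let $y\notin\{z,g^{-1}z\}$ be conical, with conical sequence $\gamma_j\to(y,b)$. Put $G_j=F\cdot\gamma_j$, $G_j'=F'\cdot\gamma_j$ and $u_j=\gamma_j^{-1}y$. The base points of $G_j$ and $G_j'$ both tend to $b$. By \eqref{eq:conical} and \eqref{eq:ball}, for large $j$ every $u'$ with $|G_j(u')-G_j(u_j)|=t_0$ gives a tuple $(G_j,G_j',u_j,u')$ of the above kind. Since $h$ and $G_j'\circ G_j^{-1}$ differ by similarities in the source and in the target,
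\[
H_h\big(F(y),t_0\norm{F\circ\gamma_j}\big)\le H.
\]
These radii tend to zero. By Theorem~\ref{thm:KK} and the removability of isolated points, $FgF^{-1}$ is quasiconformal on $\Sb^n$, with dilatation bounded independently of $g$.

\medskip
\emph{Step 3: the lattice.} If $n\ge2$, Theorem~\ref{thm:Tukia} gives a quasiconformal homeomorphism $f$ of $\Sb^n$, fixing $\infty$, such that $\phi=f\circ F$ conjugates the action of $\Gamma$ to a M\"obius action $\pi$. If $n=1$, a topological conjugacy $\phi$ to a M\"obius action exists by the convergence group theorem \cite{TukiaF,Gabai,CJ}. In both cases the convergence property implies that $\pi$ has finite kernel and discrete image. Every point of $\Sb^n$ is a conical or bounded parabolic limit point of $\pi(\Gamma)$, so $\pi(\Gamma)$ has finite covolume \cite{BowditchGF}.

\medskip
\emph{Step 4: for $n\ge2$, the conjugacy is a projection.} A quasiconformal map has an invertible derivative almost everywhere. So there is a conical point $y\ne z$ such that $f$ has an invertible derivative $L$ at $x=F(y)$. Take a conical sequence as in \eqref{eq:conical}, and put $t_j=\norm{F\circ\gamma_j}$, so that $t_j\to0$. We may assume that $F\cdot\gamma_j$ converges to some $F_\infty\in\Ec$, based at $b$. On $\Lambda\setminus\{b\}$ we have $(F\circ\gamma_j-x)/t_j\to F_\infty-F_\infty(a)$, and hence
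\[
\frac{\pi(\gamma_j)\circ\phi-f(x)}{t_j}=\frac{f\circ F\circ\gamma_j-f(x)}{t_j}\longrightarrow\Psi:=L\circ\big(F_\infty-F_\infty(a)\big).
\]
The left side is $M_j\circ\phi$ for M\"obius transformations $M_j$. Since $\Psi$ is injective on $\Lambda\setminus\{b\}$, a subsequence of $M_j$ converges to a M\"obius transformation $M$. Then $M\circ\phi=\Psi$ on $\Lambda\setminus\{b\}$. Replace $\phi$ by $M\circ\phi$, and $\pi$ by its conjugate under $M$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

We now determine Zariski closures. We use the following standard facts. A connected Lie subgroup of $\PGL(V)$ which acts irreducibly is semisimple with trivial center. If it is written as a direct product, then $V$ is a tensor product of faithful irreducible projective representations of the factors. Changing the Hermitian product changes singular values only by bounded factors.

\begin{theorem}\label{thm:closure}
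Let $\rho:\Gamma\to\PGL(V)$ be irreducible and admissible, and suppose that $\delta(\rho)=n\ge2$. Then $\rho(\Gamma)$ is a lattice in its Zariski closure $\Gsf$, and $\Gsf^0\cong\SO_0(n+1,1)$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:top}, $\rho$ is strongly irreducible. Passing to a finite index subgroup, we may assume that $\rho(\Gamma)\subset\Gsf^0$ and, by Selberg's lemma, that $\Gamma$ is torsion-free. Then $\rho$ is injective, because $\xi$ is an embedding and the action on $\Lambda$ has finite kernel.

Suppose first that $\Gsf^0$ is simple. Take $\pi$ and $\phi$ from Theorem~\ref{thm:uniformization}, with $\phi$ equal on $\Lambda\setminus\{b\}$ to a projection $\Psi:\mathbb A_b\to\Rb^n$. Let
\[
\Lsf\subset\Gsf\times\Isom(\Hb^{n+1})\qquad\text{and}\qquad\Sigma\subset\Pb(V)\times\Sb^n
\]
be the Zariski closures of $\{(\rho(\gamma),\pi(\gamma))\}$ and $\{(\xi(y),\phi(y))\}$. Then $\Lsf$ preserves $\Sigma$. The set of pairs $(p,w)$ with $p\notin\mathbb A_b$ or $w=\Psi(p)$ is Zariski closed, so it contains $\Sigma$. If $(\mathrm{id},M)\in\Lsf$, it follows that $M\phi(y)=\phi(y)$ for all $y\ne b$, so that $M=\mathrm{id}$.

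Thus $\Lsf\to\Gsf$ is injective. Its image is Zariski dense, and so has finite index. Therefore $\Lsf^0$ is the graph of a homomorphism $\Gsf^0\to\SO_0(n+1,1)$, which sends $\rho(\gamma)$ to $\pi(\gamma)$ for $\gamma$ in a finite index subgroup. This homomorphism is injective because $\Gsf^0$ is simple with trivial center. It is surjective by the Borel density theorem. This proves the theorem in the simple case.

In general, write $\Gsf^0=\Gsf_1\times\dots\times\Gsf_p$ with simple factors, and correspondingly $\rho=\rho_1\otimes\dots\otimes\rho_p$. A limit of tensor products of operators has rank one only if the limit of each factor has rank one. So, by (A2), each $v_y$ and each $\ell_y$ is a pure tensor, and the factors satisfy (A1) and (A2) for the $\rho_i$. For a product Hermitian structure, $r=\max_ir_i$ and the ratio $\sigma_1/\sigma_N$ is multiplicative. So each $\rho_i$ satisfies (A3) and $\delta(\rho_i)\le n$.

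By Theorem~\ref{thm:inequality} and the simple case, each $\rho_i$ embeds $\Gamma$ as a lattice in $\Gsf_i\cong\SO_0(n+1,1)$. If $p\ge2$, Mostow--Prasad rigidity \cite{Mostow,Prasad} places $(\rho_1,\rho_2)(\Gamma)$ in the graph of an isomorphism $\Gsf_1\to\Gsf_2$. This contradicts Zariski density, so $p=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Lemma~\ref{lem:top} to $\wedge^k\Cb^d$, and let $\rho$ be the resulting representation on $V_1/V_0$. Then $n\le\delta(\rho)\le\delta^{\alpha_k}(\Gamma)$ by Theorem~\ref{thm:inequality}. If $\delta^{\alpha_k}(\Gamma)=n$, then Theorems~\ref{thm:uniformization} and~\ref{thm:closure} give (1) and (2).
\end{proof}

Let $\Hsf=\SO_0(n+1,1)$, and let $X$ generate a unit speed translation along a geodesic through a point $o\in\Hb^{n+1}$. Each $h\in\Hsf$ equals $k_1\exp(tX)k_2$, where the $k_i$ fix $o$ and $t$ is the distance from $o$ to $h(o)$. On representations of the Lie algebra of $\Hsf$ we use Hermitian products for which the stabilizer of $o$ is unitary and $X$ is self-adjoint. The eigenvalues of $\operatorname{ad}X$ are $0$ and $\pm1$. So the distinct eigenvalues of $X$ in an irreducible representation form a progression with step $1$.

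\begin{proof}[Proof of Theorem~\ref{thm:irreducible}]
We may pass to a finite index subgroup and assume that $\Gamma\subset\Gsf^0$.

Suppose that $\delta^{\alpha_k}(\Gamma)=n$. The representation $\wedge^k\Cb^d$ is completely reducible. By Lemma~\ref{lem:top}, the span $V$ of the limit set carries an irreducible admissible representation $\rho$, and $\delta(\rho)=n$. Let $\Ksf$ be the kernel of $\Gsf^0\to\PGL(V)$. By Theorem~\ref{thm:closure}, $\Gsf^0=\Hsf\times\Ksf$, and $\Gamma$ projects to a lattice in $\Hsf$. It remains to show that $\Ksf$ is compact, since the discrete group $\Gamma$ is then a lattice in $\Gsf$.

Write $\Cb^d=W\otimes U$, where $\Hsf$ acts on $W$ and $\Ksf$ acts on $U$. Let $\tau:\Gamma\to\Ksf\subset\PGL(U)$ be the second component, which is irreducible. The lattice has full limit set in $\Sb^n$. So there are elements of $\Gamma$ whose $\Hsf$-components are $k_j\exp(t_jX)k_j'$, with $k_j\to\mathrm{id}$ and $t_j\to\infty$. By (A2), the top eigenspace of $X$ in $V$ is therefore a line $\wedge^kx$ with $x\in\Lambda_k(\Gamma)$. The $k$-plane $x$ is invariant under $X$ and $\Ksf$. So $x=W'\otimes U$ for an $X$-invariant subspace $0\ne W'\ne W$.

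Let $w\in W'$ be an eigenvector for the smallest eigenvalue $\mu$ of $X$ on $W'$. Let $w'\in(W')^\perp$ be an eigenvector for the largest eigenvalue $\mu'$ on $(W')^\perp$. The spectrum of $X$ on $W$ has no gap longer than $1$, so $\mu'\ge\mu-1$.

Let $\gamma\in\Gamma$. Up to unitary factors, $\gamma$ acts on $\Cb^d$ as $g=\exp(tX)\otimes D$. Here $t\ge0$, and $D$ is positive definite with $\det D=1$ and $\norm D=\norm{\tau(\gamma)}$. We have $r(\gamma)=e^{-t}$ for the representation $\rho$. The eigenvalue $\beta$ of $\wedge^kg$ on $\wedge^kx$ is the norm of $\wedge^k\gamma$ restricted to $V$. So $\beta\asymp\norm{\wedge^k\gamma}$ by Lemma~\ref{lem:top}.

Let $u$ and $u'$ be eigenvectors for the smallest and largest eigenvalues of $D$. In an orthogonal eigenbasis of $x$ containing $w\otimes u$, replace this vector by $w'\otimes u'$. The wedge of the new family is an eigenvector of $\wedge^kg$, orthogonal to $\wedge^kx$, with eigenvalue at least $\beta e^{-t}\norm D$. Therefore
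\[
\frac{\sigma_{k+1}(\gamma)}{\sigma_k(\gamma)}=\frac{\norm{\wedge^2(\wedge^kg)}}{\norm{\wedge^kg}^2}\ge\frac{\beta^2e^{-t}\norm D}{\norm{\wedge^kg}^2}\ge c\norm{\tau(\gamma)}r(\gamma),
\]
with $c>0$ independent of $\gamma$. Since $\delta^{\alpha_k}(\Gamma)=n$, Theorem~\ref{thm:regular} applies and shows that $\tau(\Gamma)$ is bounded. It is Zariski dense in $\Ksf$, so $\Ksf$ is compact.

Conversely, suppose that $\Gamma$ is a lattice in $\Hsf\times\Ksf$ with $\Ksf$ compact. Write $\Cb^d=W\otimes U$ as before, with $\Ksf$ acting unitarily. Let $\mu_1\ge\dots\ge\mu_d$ be the eigenvalues of $X$ on $\Cb^d$. If the $\Hsf$-component of $\gamma$ moves $o$ a distance $t$, then $\sigma_i(\gamma)=e^{t\mu_i}$. Now $\mu_k-\mu_{k+1}\in\{0,1\}$, and $\sigma_k/\sigma_{k+1}$ is unbounded on $\Gamma$. So $\sigma_k(\gamma)/\sigma_{k+1}(\gamma)=e^t$. Hence $\delta^{\alpha_k}(\Gamma)$ is the critical exponent of a lattice in $\Isom(\Hb^{n+1})$, which is $n$.
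\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
By Theorems~\ref{thm:general} and~\ref{thm:irreducible}, we need only identify $\Gsf$ when $\delta^{\alpha_k}(\Gamma)=2$. In the notation above, $\Hsf\cong\PSL(2,\Cb)$ and $W=\mathrm{Sym}^i\Cb^2\otimes\overline{\mathrm{Sym}^j\Cb^2}$ for some $i$ and $j$. The Anosov conditions imply that the adjacent eigenvalues $\mu_k$ and $\mu_{k+1}$ are both simple. So $\dim U=1$. If $i,j\ge1$, then only the two extreme eigenvalues are simple, and they are not adjacent. So $ij=0$, and $\Gsf^0$ is the image of a holomorphic irreducible representation of $\PSL(2,\Cb)$.

Each element of $\Gsf$ induces a holomorphic automorphism of $\Gsf^0$, and such automorphisms are inner. By Schur's lemma, $\Gsf=\Gsf^0$.
\end{proof}

\section{Limit sets of dimension one}\label{sec:curves}

The last ingredient for Theorem~\ref{thm:simple} is the following.

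\begin{theorem}\label{thm:curves}
Let $\rho:\Gamma\to\PGL(V)$ be irreducible and admissible, and suppose that $n=1$. Then $\delta(\rho)=1$ if and only if $\xi(\Lambda)$ is a rectifiable Jordan curve. If this holds and $N\ge3$, then $\inf_\gamma\sigma_3(\rho(\gamma))/\sigma_2(\rho(\gamma))=0$.
\end{theorem}

\begin{proof}
We first note that for every non-empty open set $O\subset\Lambda$, the vectors $v_y$ with $y\in O$ span $V$. Indeed, take $\gamma_j\to(a,b)$ with $a\in O$. By irreducibility, and since $\Lambda$ is perfect, there are $y_1,\dots,y_N\ne b$ such that the $v_{y_i}$ form a basis. For large $j$, all the points $\gamma_jy_i$ lie in $O$.

Suppose that $\delta(\rho)=1$. Then $\Lambda$ is a circle, by Theorem~\ref{thm:uniformization}. Let $\nu$ be the measure of Lemma~\ref{lem:measure} for trivial $\tau$, and let $Q\subset\Lambda\setminus\{z\}$ be compact. By Lemmas~\ref{lem:small} and~\ref{lem:measure}, there is $c>0$ such that each conical $y\in Q$ satisfies $\xi_*\nu(B(\xi(y),t))\ge ct$ for arbitrarily small $t$. The covering argument of Lemma~\ref{lem:vitali} then shows that $\xi(Q)$ has finite one-dimensional Hausdorff measure. Two such sets $Q$ cover $\Lambda$, so $\xi(\Lambda)$ is rectifiable.

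Conversely, suppose that $\xi(\Lambda)$ is a rectifiable Jordan curve. Fix two disjoint closed arcs of $\Lambda$, and decrease $\epsilon_0$ so that every $K_{\epsilon_0}(z')$ contains one of them. In each arc choose points $y_i$ for which the $v_{y_i}$ form a basis. For every $\gamma$ we have
\[
\max_{i,i'}\norm{\gamma v_{y_i}\wedge\gamma v_{y_{i'}}}\ge c\,\sigma_1(\gamma)\sigma_2(\gamma),\qquad\norm{\gamma v_{y_i}}\le\sigma_1(\gamma).
\]
So $\xi(\Oc^z(\gamma))$ contains an arc of diameter at least $c\,r(\gamma)$.

Let $F:\mathbb A_z\to\Rb^{2N-2}$ be a normalized projection which is an affine isomorphism. Let $Q\subset\Lambda\setminus\{z\}$ be compact, and consider the elements $\gamma$ with $\Oc^z(\gamma)\subset Q$. Since $F$ is bi-Lipschitz on $\xi(Q)$, the last paragraph, \eqref{eq:diam} and Lemma~\ref{lem:small} give $\norm{F\circ\gamma}\asymp r(\gamma)$. By Lemma~\ref{lem:neighbors}, the shadows with $2^{-j-1}<\norm{F\circ\gamma}\le2^{-j}$ have uniformly bounded overlap. Comparing lengths, we see that there are $O(2^j)$ such elements $\gamma$. So the sum of $r(\gamma)^s$ over the elements under consideration converges for $s>1$.

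Choose $z_1\ne z_2$ and compact sets $Q_i\subset\Lambda\setminus\{z_i\}$ whose interiors cover $\Lambda$. If $\gamma_j\to(a,b)$ with $a\in\operatorname{int}Q_i$, then $\Oc^{z_i}(\gamma_j)\subset Q_i$ for large $j$. So these two choices account for all but finitely many elements of $\Gamma$, and $\delta(\rho)\le1$. Equality follows from Theorem~\ref{thm:inequality}.

Finally, a rectifiable Jordan curve has a tangent line at almost every point. So there are a conical point $y$ and a complex projective line $\Pi$ through $\xi(y)$ such that the distance from $\xi(y')$ to $\Pi$ is $o(\dist_{\Pb(V)}(\xi(y'),\xi(y)))$ as $y'\to y$. Take a conical sequence $\gamma_j\to(y,b)$, and points $y_1,\dots,y_N\ne b$ giving a basis. Fix $z\ne y$. For small $\epsilon$ and large $j$, the shadow $\Oc^z_\epsilon(\gamma_j)$ contains $y$ and all the $\gamma_jy_i$. By Lemma~\ref{lem:small}, the points $\xi(\gamma_jy_i)$ lie within $O(r(\gamma_j))$ of $\xi(y)$, and hence within $o(r(\gamma_j))$ of $\Pi$. So the wedge of any three of the vectors $\gamma_jv_{y_i}$ has norm $o(\sigma_1(\gamma_j)^3r(\gamma_j)^2)$. This means that $\sigma_1\sigma_2\sigma_3=o(\sigma_1\sigma_2^2)$ along the sequence.
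\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
There is an absolutely irreducible real representation $\Phi$ of $\Gsf$ whose highest restricted weight $\chi$ has multiplicity one and is a positive multiple of the fundamental weight of $\alpha$. It induces a smooth embedding of $\Gsf/\Psf_\alpha$ into projective space. For a suitable inner product, $\log(\sigma_1/\sigma_2)(\Phi(g))=\alpha(\kappa(g))$, where $\kappa$ is the Cartan projection. The group $\Phi(\Gamma)$ is relatively $\Psf_1$-Anosov, and its limit set is the image of $\Lambda_\alpha(\Gamma)$. See \cite[\S3]{GGKW} and \cite[\S13]{ZZ} for these facts.

The complexification $\rho$ of $\Phi|_\Gamma$ is therefore irreducible and admissible, with $\delta(\rho)=\delta^\alpha(\Gamma)$. The inequality and the two equivalences follow from Theorems~\ref{thm:inequality}, \ref{thm:closure} and~\ref{thm:curves}, together with the fact that lattices in $\SO_0(n+1,1)$ have critical exponent $n$.

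Applying $\mathfrak g_{-\alpha}$ to a highest weight vector embeds $\mathfrak g_{-\alpha}$ in the weight space of $\chi-\alpha$. If $\dim\mathfrak g_\alpha\ge2$, we thus have $\sigma_2=\sigma_3$ on all of $\Phi(\Gsf)$. By Theorem~\ref{thm:curves}, this rules out equality when $n=1$.
\end{proof}

\end{document}
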